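# Algebraic cycles on complex and quaternionic varieties of low degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the group of algebraic $p$–cycles on any subvariety $Y\subset\mathbb P^N$, however singular, defined by equations whose degrees satisfy $\sum d_i^p\le N$. The cycle map from Lawson homology to singular homology is an isomorphism, with integer coefficients and in every degree. If $Y$ is quaternionic, the homotopy groups of its quaternionic cycles are the twisted homology groups of its quotient by the involution. Both results follow from a theorem on families, a homotopical form of the Tsen–Lang theorem, in which the numerical bound is sharp.

## 1 Introduction

Lawson [L] showed that the group of algebraic $p$–cycles on complex projective space has the homotopy type of the group of all integral $2p$–cycles. Lawson, Lima-Filho and Michelsohn [LLM] computed the homotopy type of the cycles fixed by the quaternionic involution of $\mathbb P(\mathbb H^m)$, and dos Santos and Lima-Filho [dSL] found the equivariant homotopy type. Behind this work lies a general question. For which varieties $Y$ is the cycle map
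$$\pi_k\mathcal Z_p(Y)\longrightarrow H_{k+2p}(Y;\mathbb Z)$$
an isomorphism for all $k\ge0$, and what happens when $Y$ is quaternionic?

We prove that it is an isomorphism whenever $Y\subset\mathbb P^N$ is cut out by forms whose degrees satisfy
$$d_1^p+\dots+d_r^p\le N. \tag{1.1}$$
No smoothness, irreducibility or genericity is assumed (Theorem 2.1). Under the same inequality we determine the homotopy type of the group of quaternionic cycles (Theorem 2.2). Both statements come from a theorem on families over an arbitrary base without real points (Theorem 2.3). For families, (1.1) cannot be weakened.

Complete integral answers were known for varieties built from affine spaces and tori, and in some cases of small dimension [Li1, FHW]. For smooth complete intersections, Theorem 2.1 was known after tensoring with $\mathbb Q$, in a somewhat larger range, by work of Peters [Pe] and Esnault, Levine and Viehweg [ELV]; see also [Vo]. That method decomposes the diagonal. It cannot control torsion, since hypersurfaces satisfying (1.1) need not have an integral decomposition of the diagonal [Sc]. One-cycles on smooth rationally connected varieties have been studied integrally in [TZ, KT] and in the recent preprint [RC]. To our knowledge, the integral statement for $p\ge2$ is new even for smooth hypersurfaces, as are the statements for singular and for quaternionic varieties.

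The proof is by induction on $p$. We regard $p$–cycles as $(p-1)$–cycles on the space of curves, and filter that space by genus. Rational bubbles vanish in the higher graded pieces, so these pieces can be assembled from spaces of rational maps. Such spaces are approximated by the solution spaces of Tsen and Lang [La], whose equations satisfy (1.1) with $p-1$ in place of $p$. Rational and elliptic curves are treated one degree at a time. The induction starts from a Lefschetz theorem.

Three ideas are borrowed. The case $p=2$ of (1.1) is the condition under which de Jong and Starr [dJS] treat spaces of rational curves as Fano varieties. The approximation of rational maps by projective spaces of sections is taken from the work of Gaitsgory [Ga] and Barlev [Ba]. Finally, Beraldo [Be] has recently proved Lang's conjecture on nonreal function fields by an extremal argument (for curves see also [Wu]). Our Lefschetz theorem for real zeros, Proposition 4.3, is a Morse-theoretic form of an argument of that kind.

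The results are stated in Section 2. Sections 3–5 prepare the proof, which is completed in Section 6. Examples and applications follow in Section 7.

## 2 Spaces of cycles on varieties of low degree

Varieties are reduced and quasi-projective, and are defined over $\mathbb R$. A complex variety may be viewed as a real variety without real points. A quaternionic variety, that is, a subvariety of $\mathbb P(\mathbb H^m)=\mathbb P^{2m-1}$ invariant under the free involution $\mathbf j$, is another such example. Homology of noncompact spaces is Borel–Moore homology.

Let $\mathcal Z_p(X)$ be the topological group of $p$–cycles on $X(\mathbb C)$, with its involution. We regard it as a connective module over the $\mathbb Z_2$–spectrum $H\underline{\mathbb Z}$. By the Dold–Thom theorem, $\mathcal Z_0(X)\simeq H\underline{\mathbb Z}\wedge X(\mathbb C)^+$.

Write $S^{\mathbb C}$ for the Riemann sphere with complex conjugation. The rule $(t,Z)\mapsto Z\times\{t\}$ defines
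$$s\colon S^{\mathbb C}\wedge\mathcal Z_p(X)\longrightarrow\mathcal Z_p(X\times\mathbb A^1)\simeq\mathcal Z_{p-1}(X).$$
Its iterate is the *cycle map* $\Phi_p\colon\mathcal Z_p(X)\to\Sigma^{-p\mathbb C}\mathcal Z_0(X)$; see [FG, Li2, dS]. Throughout, $p\ge1$.

**Theorem 2.1.** *Let $Y\subset\mathbb P^N_{\mathbb C}$ be the common zero set of forms of degrees $d_1,\dots,d_r$ satisfying (1.1). Then the cycle map $\pi_k\mathcal Z_p(Y)\to H_{k+2p}(Y;\mathbb Z)$ is an isomorphism for all $k\ge0$. Hence*
$$\mathcal Z_p(Y)\simeq\prod_{k\ge0}K\big(H_{k+2p}(Y;\mathbb Z),k\big).$$

Let $\mathcal Z_{p,\mathbb H}(Y)$ denote the group of $\mathbf j$–fixed cycles on a quaternionic variety. Let $\widetilde{\mathbb Z}$ be the sign local system of the double cover $Y\to Y/\mathbf j$.

**Theorem 2.2.** *Let $Y\subset\mathbb P(\mathbb H^m)$ be the common zero set of forms with $\mathbf j$–invariant span, whose degrees satisfy (1.1) with $N=2m-1$. Then the cycle map $\pi_k\mathcal Z_{p,\mathbb H}(Y)\to H_{k+2p}(Y/\mathbf j;\widetilde{\mathbb Z}^{\otimes p})$ is an isomorphism for all $k\ge0$. Hence*
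$$\mathcal Z_{p,\mathbb H}(Y)\simeq\prod_{k\ge0}K\big(H_{k+2p}(Y/\mathbf j;\widetilde{\mathbb Z}^{\otimes p}),k\big).$$

When there are no equations, these are the groups found in [LLM, Theorem 2.3]. Our main result is the following.

**Theorem 2.3.** *Let $B$ be a variety with $B(\mathbb R)=\emptyset$, and let $V$ be a vector bundle of rank $N+1$ on $B$. Let $Y\subset\mathbb P(V)$ be defined, locally on $B$, by forms of degrees $d_1,\dots,d_r$ that satisfy (1.1) and are not all equal to $1$. Then for $U=\mathbb P(V)-Y$ the cycle map*
$$\Phi_p\colon\mathcal Z_p(U)\longrightarrow\Sigma^{-p\mathbb C}\mathcal Z_0(U)$$
*is an equivalence of $\mathbb Z_2$–spectra.*

*Proof of Theorems 2.1 and 2.2, assuming Theorem 2.3.* Let $C_p(X)$ be the cofibre of $\Phi_p$, and put $C_p(X)=0$ for $p\le0$. A closed subvariety and its complement give a cofibre sequence for $C_p$. A vector bundle $E\to X$ of rank $a$ has $C_p(E)\simeq C_{p-a}(X)$, and
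$$C_p(\mathbb P(E))\simeq\bigoplus_{i<a}C_{p-i}(X). \tag{2.1}$$
These properties also follow from (M2)–(M4) below.

Let $P$ be the ambient space and $Q=\mathbb P(\mathbb H)$. The space $P$ is stratified by vector bundles over a complex point, or over $Q$. For a complex point and for $Q$, every $C_l$ has homotopy only in negative degrees. Indeed, the only group to check is $H_2(Q/\mathbf j;\widetilde{\mathbb Z})\cong\mathbb Z$, and it is generated by the class of $Q$. Thus $\pi_kC_p(P)=0$ for $k\ge0$. This also settles the case of linear equations.

It remains to show that $C_p(U)=0$ for $U=P-Y$, since then $C_p(Y)\simeq C_p(P)$. In the complex case this is Theorem 2.3 over a point.

In the quaternionic case, $P\times Q$ is the projectivization of the real vector bundle $\mathbb H^m\otimes_{\mathbb C}\mathcal O(1)$ on $Q$. The equations of each degree span a real subbundle of the corresponding bundle of forms. Hence $C_p(U\times Q)=0$ by Theorem 2.3. For the same reason $U\times Q$ is a projective bundle over $U$, so $C_p(U)=0$ by (2.1).

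Finally, since $\mathbf j$ acts freely, the fixed points of $\Sigma^{-p\mathbb C}\mathcal Z_0(Y)$ are its homotopy orbits. Their homotopy groups are $H_{k+2p}(Y/\mathbf j;\widetilde{\mathbb Z}^{\otimes p})$. ∎

## 3 Motives of spaces of curves

We work in Voevodsky's category of effective motives over $\mathbb R$, with arbitrary direct sums. Put $\mathbb L=\mathbb Z(1)[2]$ and $\Omega=\underline{\mathrm{Hom}}(\mathbb L,-)$. Let $M(\mathcal F)$ be the motive of a presheaf with transfers $\mathcal F$. Let $z(X,p)$ be the presheaf of equidimensional cycles of relative dimension $p$ on $X$, and put $M^c(X)=M(z(X,0))$. We use four known facts.

**(M1)** If every section of $\mathcal F$ over a smooth variety vanishes on some smooth proper birational modification, then $M(\mathcal F)=0$ [V1, Theorem 4.1.2].

**(M2)** The motives $M^c$ satisfy localization, the Künneth formula and the projective bundle formula. A vector bundle $E\to X$ of rank $a$ has $M^c(E)=M^c(X)\otimes\mathbb L^a$. Moreover $\Omega(M\otimes\mathbb L)=M$ for every $M$ [V1, V2].

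**(M3)** We have $\Omega^pM^c(X)\cong M(z(X,p))$. The counit $\Omega^pM^c(X)\otimes\mathbb L\to\Omega^{p-1}M^c(X)$ is the product map $z(X,p)\otimes z(\mathbb A^1,0)\to z(X\times\mathbb A^1,p)$, followed by the inverse of flat pull-back [FV, V1, HK].

**(M4)** There is an exact monoidal functor $\mathrm{Re}$ from motives to $H\underline{\mathbb Z}$–modules. It preserves sums, and it sends $M(z(X,p))$ to $\mathcal Z_p(X)$, compatibly with products and flat pull-back. This is the semi-topological realization of [FW, FHW], in the real form of [HV].

Let $s_0M$ be the cone of the counit $\Omega M\otimes\mathbb L\to M$.

**Definition 3.1.** Let $h^0_*(M)$ be the sum of the homotopy groups of $\mathrm{Re}\,M$ and those of its fixed points. For $p\ge1$ put
$$h^p_*(M)=\bigoplus_{i=0}^{p-1}h^0_*(s_0\Omega^iM).$$
We call $M$ *$p$–null* if $h^p_*(M)=0$. For a variety $X$ we apply these terms to $M^c(X)$.

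Each $h^p_*$ is a homology theory that commutes with sums. The following properties are immediate.

**(H1)** If $X$ is $p$–null, then $\Phi_p$ is an equivalence for $X$.

**(H2)** For $p\ge2$, a motive $M$ is $p$–null if it is $1$–null and $\Omega M$ is $(p-1)$–null.

**(H3)** Let $E$ be a vector bundle of rank $a$ over any variety. Then $h^0_k(E)=0$ for $k<a$, and $E$ is $p$–null for $1\le p\le a$.

**(H4)** For $p\ge1$, a $\mathbb G_m$–torsor over a $p$–null variety is $p$–null.

We shall need the motives of some spaces that are not varieties. It is enough to know how their points specialize.

Consider algebraically closed fields $K$ of finite transcendence degree over $\mathbb R$. A *place* $\sigma$ from $K$ to $K'$ is an $\mathbb R$–homomorphism from a valuation ring $R_\sigma$ of $K$ to $K'$ that kills the maximal ideal. Places form a category, which contains the field embeddings. Specialization of cycles makes $Z_p(X)\colon K\mapsto Z_p(X_K)$ a functor on this category.

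**Definition 3.2.** A *cycle functor* is a functor $A$ from places to abelian groups, together with a basis of each $A(K)$, whose elements we call points. We require:

1. Field embeddings take points to points, and places take points to sums of points.
2. Every point is the image of a point under a natural transformation $Z_0(T)\to A$, for some variety $T$.

We call $A$ a *space* if every place takes each point to a point or to zero. A set of points is *closed* if it spans a subfunctor.

The functor $Z_p(X)$ is a cycle functor, as Chow varieties show. A closed set and the quotient by it again define cycle functors. For condition 2, replace $T$ by the closure of the given point. We identify a variety $T$ with the space $Z_0(T)$.

For $S$ smooth, let $\underline A(S)$ be the group of rules $a$ that assign to each $s\in S(K)$ an element $a(s)\in A(K)$, subject to
$$a(\sigma s)=\sigma a(s)\quad\text{whenever }s\in S(R_\sigma).$$
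Summing over the fibres of a finite correspondence makes $\underline A$ a presheaf with transfers. Put $M(A)=M(\underline A)$ and $h^p_*(A)=h^p_*(M(A))$.

**Lemma 3.3.** *A closed set $A'\subset A$ gives an exact triangle $M(A')\to M(A)\to M(A/A')$. The functor $M$ takes increasing unions of closed sets to homotopy colimits. Finally, $M(Z_p(X))\cong M(z(X,p))$.*

*Proof.* Let $S$ be smooth and connected, with function field $E$. Every point of $S$ is a specialization of the generic point. So $\underline A(S)$ injects into the Galois invariants of $A(\bar E)$, and a section lies in a closed set as soon as its generic value does. This proves the assertion about unions.

The Galois invariants have a basis consisting of the orbit sums of points. We claim that each orbit sum extends to a section over a smooth proper modification of $S$.

Lift the point to $t\in T(\bar E)$ as in condition 2. By flattening and resolution, the orbit of $t$ extends to a section of $z(T,0)$ over such a modification. Its image in $\underline A$ has as generic value a positive multiple of the given orbit sum. All its other values are specializations of this one, so the section can be divided by that multiple. This proves the claim.

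It follows that (M1) applies to the cokernel of $\underline A/\underline A'\hookrightarrow\underline{A/A'}$. By flattening, it also applies to the cokernel of $z(X,p)\hookrightarrow\underline{Z_p(X)}$. ∎

**Lemma 3.4.** *The motive $s_0M^c(U)$ is that of the quotient of $Z_1(U\times\mathbb A^1)$ by the closed set $A$ of curves of the form $\Gamma\times\{t\}$.*

*Proof.* By (M3) it suffices to show that the product map $M(Z_1(U))\otimes M^c(\mathbb A^1)\to M(A)$ is an isomorphism. Filter both sides by the degree of $\Gamma$. On the graded pieces we obtain the Künneth map $M^c(T)\otimes M^c(\mathbb A^1)\to M^c(T\times\mathbb A^1)$, where $T$ is the Chow variety of irreducible curves of the given degree. ∎

## 4 Systems of forms and their real zeros

Spaces of curves on a variety without real points may have real points. For this reason we must enlarge the class of equations before starting the induction.

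**Definition 4.1.** A *system* over a variety $S$ is a vector bundle $V$ of rank $n$ together with forms $F=(F_1,\dots,F_r)$ on $V$, of degrees $d_i\ge1$ not all equal to $1$. Its *complement* is the open set $U(F)\subset\mathbb P(V)$ where $F\neq0$.

A *null frame* of length $c$ consists of a subbundle $V'\subset V$ of rank $n'$ and bundle maps $A_1,\dots,A_c\colon V'\to V$. For all $s\in S(\mathbb C)$, $x\in V_s$ and $\eta\in V'_s$ we require:

- (N1) If $dF_x(\eta)=0$, then $dF_x(A_a\eta)=0$ for all $a$.
- (N2) $d^2F_x(\eta,\eta)+\sum_a d^2F_x(A_a\eta,A_a\eta)=0$.

The system is *$p$–admissible* if either

- (a) $S(\mathbb R)=\emptyset$ and $\sum d_i^p<n$, or
- (b) it has a null frame with $\sum d_i^p+p(c+1)<n'$.

Admissibility is preserved by base change and by lowering $p$.

If $S$ is affine and has no real points, the real Nullstellensatz gives functions on $S$ with $1+\sum A_a^2=0$. These form a null frame with $V'=V$. So in both cases there is, locally on $S$, a null frame with
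$$\sum d_i^p<n'. \tag{4.1}$$

By (H1), Theorem 2.3 is a consequence of the next statement, which is proved in Section 6.

**Theorem 4.2.** *The complement of a $p$–admissible system is $p$–null.*

The induction starts from the following Lefschetz theorem.

**Proposition 4.3.** *For any system, $H_k(U(F)(\mathbb C);\mathbb Z)=0$ for $k<n-r$. If the system has a null frame, then $h^0_k(U(F))=0$ for $k<(n'-r)/(c+1)$.*

*Proof.* Write $U=U(F)$ and $q=(n'-r)/(c+1)$. We first take coefficients in a field.

A complex fibre of $U\to S$ is a union of $r$ smooth affine open sets of dimension $n-1$. Its cohomology therefore vanishes above degree $n+r-2$. By duality, its cohomology with compact supports vanishes below degree $n-r$.

Now consider a real fibre. Choose a Euclidean norm on $V_s$, and regard $\varphi=\sum F_i^2$ as a function on the unit sphere, and hence on the real projective space. Let $x$ be a critical point with $\varphi(x)>0$. By Euler's formula,
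$$d\varphi_x=\lambda\langle x,\cdot\rangle,\qquad\lambda=2\sum d_iF_i(x)^2>0.$$
So $H=\ker dF_x$ is tangent to the sphere. On $H$ the Hessian is $b(\xi)-\lambda|\xi|^2$, where
$$b(\xi)=2\sum F_i(x)\,d^2F_{i,x}(\xi,\xi).$$

Let $H^+\subset H$ be the positive eigenspace of $b|_H$, and let $\iota$ be its codimension in $H$. The index of $x$ is at least $\iota$. By (N1) there is a linear map
$$H\cap V'_s\longrightarrow(H/H^+)^{c+1},\qquad\eta\mapsto(\eta,A_1\eta,\dots,A_c\eta).$$
By (N2) we have $b(\eta)+\sum b(A_a\eta)=0$, so this map is injective. Since $\dim(H\cap V_s')\ge n'-r$, we obtain $\iota\ge q$.

For small $\delta>0$, the zero set of $\varphi$ is a deformation retract of $\{\varphi\le\delta\}$. Above this level, replace $\varphi$ by a $C^2$–close Morse function. Its critical points there still have index at least $q$ [Mi, §22]. So the real fibre of $U$ has no cohomology with compact supports below degree $q$.

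The Leray spectral sequence gives the same vanishing for the total spaces $U(\mathbb C)$ and $U(\mathbb R)$. Since the coefficient field is arbitrary, their integral homology vanishes in the stated ranges.

It follows that the free $\mathbb Z_2$–space $U(\mathbb C)-U(\mathbb R)$ has no homology below degree $q$. By the homotopy orbit spectral sequence, neither does its quotient. The groups $h^0_k(U)$ are built by exact sequences from the groups just considered. ∎

## 5 The genus filtration

After stratifying the base, any admissible system can be put in the following *standard form*. The base $S$ is affine and $V$ is trivial. There is a null frame satisfying (4.1), which in case (b) is the given one, and $V'$ is a coordinate subspace. The variety $S$ is embedded in an affine space so that the coefficients of the $F_i$ and the $A_a$ are among the coordinates.

Let $\bar S$ be the projective closure of $S$, and let $z$ be the section of $\mathcal O(1)$ that vanishes at infinity. Then $zF_i$ and $zA_a$ have coefficients in $H^0(\bar S,\mathcal O(1))$. Put $U=U(F)\subset\mathbb P^{n-1}\times\bar S$.

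An irreducible curve $\Gamma\subset U_K$ has a smooth projective model $C$, with maps $y\colon C\to\mathbb P^{n-1}$ and $\phi\colon C\to\bar S$. Let $g$ be the genus of $C$, and let $e$ and $\beta$ be the degrees of $y^*\mathcal O(1)$ and $\phi^*\mathcal O(1)$.

**Definition 5.1.** If $\beta>0$ or $g\ge2$, we call $\Gamma$ *stable*. Its *type* is then the positive integer $\nu=2g-2+3\beta$, the degree of $\Lambda=\omega_C\otimes\phi^*\mathcal O(3)$.

Otherwise $\Gamma$ is *unstable*, and its type is the pair $(e,g)$, where $e\ge1$ and $g\le1$.

We order the unstable types lexicographically and place the stable types after them. This is a well-ordering.

To each type $\theta$ we attach a stack $\mathcal M_\theta$.

- For $\theta=\nu$, it classifies the stable maps $\phi\colon C\to\bar S$ such that $C$ is smooth, $\deg\Lambda=\nu$, and the image meets $S$.
- For $\theta=(e,g)$, it classifies triples $(b,C,L)$, where $b\in S$, $C$ is smooth of genus $g$, and $L$ is a line bundle of degree $e$.

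A curve of type $\theta$ determines an object of $\mathcal M_\theta$; in the unstable case we take $L=y^*\mathcal O(1)$.

Each $\mathcal M_\theta$ is of finite type. It carries a vector bundle on whose fibres the stabilizers act faithfully, namely $H^0(\Lambda^3)$ or $H^0(L^3)\oplus H^0(L^4)$. The stabilizers are finite in the stable case. For type $(e,1)$ they are extensions of finite groups by $\mathbb G_m$, and for type $(e,0)$ they are $GL_2/\mu_e$.

**Lemma 5.2.** *Let $\Gamma$ have type $\theta$, and let $\sigma$ be a place. Every component of $\sigma\Gamma$ has type at most $\theta$. At most one component $\Gamma_0$ has type $\theta$, and it has multiplicity one.*

*If $\Gamma_0$ exists, the object of $\mathcal M_\theta$ determined by $\Gamma$ extends canonically over $R_\sigma$, and its special fibre is the object determined by $\Gamma_0$. This special fibre defines the only valuation of $K(C)$ over $R_\sigma$ that is centred at the generic point of $\Gamma_0$.*

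*Proof.* Extend $(y,\phi)$ to a stable map over $R_\sigma$, using the properness of the stack of stable maps [FP]. The image cycle of its special fibre, restricted to $U$, is $\sigma\Gamma$.

Suppose $\theta=(e,g)$. The components of the special fibre are contracted by $\phi$, have genus at most $g$, and have degrees adding up to $e$. If the image of one of them has type $(e,g)$, the others form contracted trees of rational curves. Stability excludes such trees. So the special fibre is smooth and maps birationally onto $\Gamma_0$.

Suppose $\theta=\nu$. Forget $y$ and stabilize. The components contracted in this process are rational and are contracted by $\phi$, so their images are points or unstable curves.

On the stabilized special fibre, $\Lambda$ is ample of degree $\nu$. Hence the normalization of each component has $2g'-2+3\beta'<\nu$, unless that fibre is smooth. By the Riemann–Hurwitz formula, a cover of degree $\mu$ multiplies $2g-2+3\beta$ by at least $\mu$. So a component of type $\nu$ occurs only when the stabilized fibre is smooth and maps birationally onto it.

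For the last assertion, note that the centre of such a valuation on the stable map must be the generic point of the unique component that dominates $\Gamma_0$. ∎

Thus the types define a filtration of $Z_1(U)$ by closed sets. The graded piece $X^\theta$ is a space, whose points are the curves of type $\theta$.

By an *$\mathcal M_\theta$–stack* we mean a morphism $\mathcal S\to\mathcal M_\theta$ that is representable by separated schemes of finite type. We define a space $X^\theta_{\mathcal S}$ as follows. Its points are pairs $(\Gamma,u)$, where $u$ is a point of the fibre of $\mathcal S$ over the object determined by $\Gamma$. The pair has a nonzero specialization exactly when $\Gamma_0$ exists and $u$ extends over $R_\sigma$. Such an extension is unique, so this defines a functor.

To check condition 2 of Definition 3.2, take a projective variety $\bar T$ that maps onto the closure of $\Gamma$ in the stack of stable maps. Let $T\subset\bar T$ be the open set where the image cycle has a component of type $\theta$ in $U$. Then $T$ maps to $\mathcal M_\theta$, and we use $T\times_{\mathcal M_\theta}\mathcal S$.

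The curves of type $\theta$ and given degree $e$ form a variety $T_{\theta,e}$, because birational maps have no automorphisms. Filtering $X^\theta_{\mathcal S}$ by $e$ gives the varieties $T_{\theta,e}\times_{\mathcal M_\theta}\mathcal S$ as graded pieces. By (H3) we conclude:

$$\text{given } q\ge 0 \text{ and } k,\quad h^q_k(X^\theta_{\mathcal V})=0\ \text{ for every vector bundle }\mathcal V\to\mathcal S\text{ of large enough rank.}\tag{5.1}$$

We now remove the automorphisms as far as possible. The group $\mathbb G_a$ acts on $(\mathbb P^1,\mathcal O(e))$, and the action on sections is
$$x(t)\mapsto(1+at)^e\,x\Big(\frac t{1+at}\Big). \tag{5.2}$$
This is the full group of automorphisms that fix the point $0$, its tangent line pointwise, and the fibre of $\mathcal O(e)$ at $0$ pointwise.

**Definition 5.3.** An $\mathcal M_\theta$–stack $\mathcal S$ is *elementary* in the following three cases, where $T$ denotes a variety.

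- (A) $\theta$ is stable and $\mathcal S=T$.
- (B) $\theta$ is unstable and $\mathcal S=T$.
- (C) $\theta=(e,0)$ and $\mathcal S=T\times B\mathbb G_a$, with the structure given by a map $T\to S$ and by (5.2).

**Lemma 5.4.** *Let $h=h^q$ with $q\ge0$. Suppose that $h_*(X^\theta_{\mathcal S'})=0$ for every elementary $\mathcal M_\theta$–stack $\mathcal S'$ that maps to $\mathcal S$. Then $h_*(X^\theta_{\mathcal S})=0$.*

*Proof.* We use induction on the largest value, in lexicographic order, of the pair (dimension, number of components) among the stabilizers of $\mathcal S$. By noetherian induction and Lemma 3.3, we may replace $\mathcal S$ by a nonempty open substack. So we may assume that $\mathcal S$ is a gerbe over a variety $T$.

Let $E$ be the faithful vector bundle described above. Define $E_0=0$, and let $E_{i+1}/E_i$ be the part of $E/E_i$ fixed by the stabilizers. After shrinking $T$, these are subbundles whose formation commutes with passage to fibres. The sequence becomes constant at some subbundle $E'$.

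Suppose $E'\ne E$, and put $\mathcal V=(E/E')^{\oplus a}$. No nonzero vector of $\mathcal V$ is fixed by a whole stabilizer. By induction, $h_*(X^\theta_{\mathcal V-0})=0$. Hence the zero section induces an isomorphism $h_k(X^\theta_{\mathcal S})\cong h_k(X^\theta_{\mathcal V})$. The latter group vanishes for large $a$, by (5.1).

Suppose $E'=E$. Then the stabilizers are unipotent. If they are trivial, we are in case (A) or (B). Otherwise $\theta=(e,0)$ and the stabilizers are isomorphic to $\mathbb G_a$.

After shrinking $T$, their fixed point is a section of the family of curves. The tangent line and the fibre of $L$ along this section descend to line bundles on $T$, which we may trivialize. These data define a morphism $\mathcal S\to T\times B\mathbb G_a$. It is a morphism of gerbes over $T$ that is bijective on stabilizers, so it is an isomorphism. This is case (C). ∎

To each elementary stack we attach a space $W$ of maps that need not be birational.

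- In case (A), the points of $W$ are pairs $(s,y)$, where $s\in T$ and $y\colon C_s\to\mathbb P^{n-1}$ is a map of any degree such that the image of $(y,\phi_s)$ meets $U$. To specialize, we specialize $s$ and specialize $y$ as a rational map. The result is zero if $s$ leaves $T$ or if the limit misses $U$. This is a subquotient of the functor of curves on $\mathcal C\times\mathbb P^{n-1}$, where $\mathcal C\to T$ is the family of curves.
- In case (B), $W$ is the variety of pairs $(s,x)$ with $x\in V\otimes H^0(C_s,L)$ and $F(x)\ne0$.
- In case (C), $W$ is the quotient by $\mathbb G_a$ of the variety of pairs $(s,x)$, where $x=x_0+x_1t+\dots+x_et^e$ has coefficients in $V$, $x_0\ne0$, and $F(x)\ne0$.

The last quotient is a variety. Indeed, (5.2) fixes $x_0$ and sends $x_1$ to $x_1+eax_0$. So wherever a linear form $\lambda$ has $\lambda(x_0)\neq0$, the equation $\lambda(x_1)=0$ defines a slice.

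**Lemma 5.5.** *The space $W$ has a well-ordered filtration by closed sets with the following graded pieces.*

1. *The first, $W^0$, consists of the constant maps. It is $U\times_ST'$, or a $\mathbb G_m$–torsor over $U\times_ST'$, for some variety $T'$.*
2. *The last is $X^\theta_{\mathcal S}$.*
3. *Every other piece has the form $X^{\theta'}_{\mathcal S'}$, where $\theta'<\theta$ and $\mathcal S'$ is an $\mathcal M_{\theta'}$–stack.*

*Proof.* A point of $W$ defines a map $f\colon C\to\mathbb P^{n-1}\times\bar S$ whose image meets $U$.

The constant maps form a closed set $W^0$. In case (A), take for $T'$ the locus where $\phi_s$ is constant. In the other cases a constant map is given by $x=v\otimes\gamma$, with $v\in V$ and $\gamma$ a section of $L$. We take $T'=\mathbb P(H^0(L))$ in case (B), and $T'=T\times\mathbb A^{e-1}$ in case (C).

A nonconstant $f$ factors through a finite map $\pi\colon C\to C'$ onto the smooth model of a curve $\Gamma$. Let $\mu$ be the degree of $\pi$, and let $\theta'$ be the type of $\Gamma$. Then $\theta'\le\theta$. Equality forces $\mu=1$, and in cases (B) and (C) it also forces $x$ to have no base points.

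Suppose that $f$ specializes in $W$ to a nonconstant map $f_0$, of degree $\mu_0$ onto its image $\Gamma_0$. The specialization of the graph of $f$ contains the graph of $f_0$. Hence $\mu\cdot\sigma\Gamma-\mu_0\Gamma_0$ is effective.

By Lemma 5.2, the type $\theta'$ cannot increase under specialization. If it stays the same, then $\mu$ cannot increase. So the lexicographic order on pairs $(\theta',\mu)$ defines a filtration by closed sets.

Fix $(\theta',\mu)$. Let $\mathcal S'$ classify the following data:

- an object $(C,\dots)$ of $\mathcal S$;
- an object $(C',\dots)$ of $\mathcal M_{\theta'}$;
- a map $\pi\colon C\to C'$ of degree $\mu$ over $\bar S$;
- in cases (B) and (C), a nonzero map $\gamma\colon\pi^*L'\to L$, with $\gamma(0)\ne0$ in case (C).

In cases (A) and (B), the fibres of $\mathcal S'\to\mathcal M_{\theta'}$ are quasi-projective schemes of morphisms. In case (C) they are quotients of such schemes by $\mathbb G_a$. The equivariant map $(\pi,\gamma)\mapsto\gamma\pi^*$ takes values in $\mathrm{Hom}(H^0(L'),H^0(\mathcal O(e)))$, and its values do not vanish at $0$. Pulling back the slices described above shows that these quotients are separated schemes. So $\mathcal S'$ is an $\mathcal M_{\theta'}$–stack. For $\theta'=\theta$ it is $\mathcal S$.

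The factorization of $f$ identifies the points of the graded piece with those of $X^{\theta'}_{\mathcal S'}$. In cases (B) and (C) we use $x=\gamma\pi^*x'$, where $x'$ is the tautological section of $V\otimes L'$. It remains to compare specializations.

If $\Gamma$ and the data in $\mathcal S'$ have a nonzero specialization, then so does $f$, with the same invariants $(\theta',\mu)$.

Conversely, suppose that $f$ specializes within the graded piece. By Lemma 5.2, the curve $C'$ has a smooth reduction $C'_0$. The valuation defined by $C_0$ restricts to a valuation centred at the generic point of $\Gamma_0$, hence to the valuation defined by $C_0'$. So $\pi$ specializes to a map $\pi_0\colon C_0\to C_0'$ through which $f_0$ factors, and $\deg\pi_0=\mu$.

The closure of the graph of $\pi$ is a relative divisor in the product of the two smooth models. Its special fibre contains the graph of $\pi_0$ and has the same bidegree, so the two are equal. Therefore $\pi$ extends to a morphism over $R_\sigma$.

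Finally, in cases (B) and (C), the section $x'$ vanishes nowhere on the model of $C'$. So $\gamma$ extends with nonzero reduction, because $x$ does. ∎

## 6 Proof of Theorem 4.2

We argue by induction on $p$. Fix a $p$–admissible system in standard form. If $p\ge2$, assume Theorem 4.2 for $p-1$. Put $h=h^{p-1}$.

**Proposition 6.1.** *In case (A) we have $h_*(W)=0$. If $p\ge2$, the same holds in cases (B) and (C).*

*Proof in case (A).* Let $L$ be a high power of $\Lambda$, of fibre degree $\ell$. The spaces $V_L=V\otimes H^0(C_s,L)$ form a vector bundle over $T$. After stratifying $T$, the coordinates of
$$zF_i(x)\in H^0\big(C_s,L^{d_i}\otimes\phi^*\mathcal O(1)\big)$$
form a system on $V_L$. It has $d_i\ell+O(1)$ forms of degree $d_i$ for each $i$. Here $O(1)$ is bounded independently of $\ell$ and $s$.

The subbundle
$$V'_L=V'\otimes z\,H^0\big(C_s,L\otimes\phi^*\mathcal O(-1)\big)$$
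has rank $n'\ell+O(1)$, and each $A_a$ maps it into $V_L$. Conditions (N1) and (N2) can be checked at the general point of $C_s$. So we have a null frame of length $c$. By (4.1),
$$\operatorname{rank}V_L'-\sum_i d_i^{p-1}\big(d_i\ell+O(1)\big)\ \ge\ \ell+O(1).$$

Let $Q_L\subset\mathbb P(V_L)$ be the complement of this system. If $p\ge2$, the system is $(p-1)$–admissible for large $\ell$, and we apply the inductive hypothesis. If $p=1$, we apply Proposition 4.3. In both cases, for each $k$,
$$h_k(Q_L)=0\quad\text{for all large }\ell. \tag{6.1}$$

Sending $[x]$ to the rational map it defines gives a natural transformation $Q_L\to W$. Let $W_{\le e}\subset W$ be the closed set where $\deg y\le e$, and let $Q_L^e$ be its preimage.

Let $J$ be the space whose points consist of a point $(s,y)$ of $W_{\le e}$ and a point $[x:w]\in\mathbb P(V_L\oplus\mathcal O)_s$ with $x\wedge y=0$. This last condition is closed under specialization. The projection $J\to W_{\le e}$ has the section $[0:1]$, so it is surjective on $h_k$.

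The closed set $\{w=0\}$ of $J$ is $Q_L^e$. Filter the quotient $J/Q_L^e$ by $\deg y$. For large $\ell$, the graded pieces are vector bundles over varieties of maps, with fibres $H^0(C_s,L\otimes y^*\mathcal O(-1))$. Their ranks are at least $\ell-e+O(1)$. By (H3), $h_k(J/Q_L^e)=0$ for large $\ell$.

It follows that $h_k(Q_L^e)\to h_k(W_{\le e})$ is surjective for large $\ell$. Its composite with the map to $h_k(W)$ factors through $h_k(Q_L)$, which vanishes by (6.1). So $h_k(W_{\le e})\to h_k(W)$ is zero for every $e$. Since $W$ is the union of the $W_{\le e}$, we get $h_k(W)=0$.

*Proof in case (B).* Put $a=h^0(C_s,L)\geq1$. Since $g\le1$ and $e\ge1$, we have $h^0(C_s,L^d)\le da$ for all $d\ge1$.

After stratifying $T$, the coordinates of the $F_i(x)$ form a system on a bundle of rank $na$, with at most $d_ia$ forms of degree $d_i$. The base $T$ maps to $S$. So in case (a) of Definition 4.1 it has no real points, and $\sum d_i^{p-1}\cdot d_ia<na$.

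In case (b), the subbundle $V'\otimes H^0(L)$ with the maps $A_a\otimes1$ is a null frame, and
$$\sum d_i^{p-1}\cdot d_ia+(p-1)(c+1)<n'a.$$

In either case the new system is $(p-1)$–admissible. The variety $W$ is a $\mathbb G_m$–torsor over its complement, so $h_*(W)=0$ by induction and (H4).

*Proof in case (C).* Regard $W$ as a variety over the space of pairs $(s,x_0)$. Stratify this space so that each stratum carries a linear form $\lambda$ with $\lambda(x_0)=1$, and so that on each stratum the vector $F(x_0)$ is either identically zero or nowhere zero. We use the slice $\lambda(x_1)=0$.

If $F(x_0)\neq0$, then $W$ is the whole slice. This is a vector bundle of rank $ne-1\ge p$, and (H3) applies.

Suppose $F(x_0)=0$. Let $\tilde V$ be the bundle of polynomials $x$ of degree at most $e$ such that $x(0)$ is a multiple of $x_0$ and $\lambda(x_1)=0$. Let $\tilde V_0\subset\tilde V$ be the subbundle where $x(0)=0$. Their ranks are $ne$ and $ne-1$.

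On $\tilde V$ the polynomial $F_i(x)$ has no constant term, so it contributes $d_ie$ forms. On $\tilde V_0$ it is divisible by $t^{d_i}$, so it contributes $d_i(e-1)+1$ forms. If $\tilde U$ and $\tilde U_0$ are the complements of these two systems, then $W=\tilde U-\tilde U_0$. It suffices to show that both systems are $(p-1)$–admissible.

In case (a) the base has no real points, and $e\sum d_i^p<ne$. Since some $d_i$ exceeds $1$, we also have
$$\sum d_i^{p-1}\big(d_i(e-1)+1\big)\le e\sum d_i^p-1<ne-1.$$

In case (b), consider the polynomials $\eta_1t+\dots+\eta_et^e$ with coefficients in $V'$ such that $\lambda(\eta_1)=0$ and $\lambda(A_a\eta_1)=0$ for all $a$. After further stratification they form a null frame for both systems, of rank at least $n'e-(c+1)$. Moreover
$$e\sum d_i^p+(p-1)(c+1)<n'e-(c+1).$$
This completes the proof. ∎

*Conclusion of the proof for $p=1$.* Pull the system back to $S\times\mathbb A^1$, and put it in standard form with the new coordinate $t$ among the coordinates. A curve on which $t$ is nonconstant is stable. Let $\mathcal M^t_\nu\subset\mathcal M_\nu$ be the open substack where $t$ is nonconstant.

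By Lemma 3.4, $s_0M^c(U)$ is filtered by the motives of the spaces $X^\nu_{\mathcal M^t_\nu}$. We show by induction on $\nu$ that $h^0_*(X^\nu_{\mathcal S})=0$ for every $\mathcal M_\nu$–stack $\mathcal S$ that maps to $\mathcal M_\nu^t$.

By Lemma 5.4 we may assume that $\mathcal S$ is elementary, and therefore in case (A). Then $h^0_*(W)=0$ by Proposition 6.1. In Lemma 5.5 the piece $W^0$ is empty. Each nonempty intermediate stack $\mathcal S'$ maps to some $\mathcal M^t_{\nu'}$ with $\nu'<\nu$, so the intermediate pieces have $h^0_*=0$ by induction. Hence the last piece $X^\nu_{\mathcal S}$ has $h^0_*=0$ as well.

Thus $h^0_*(s_0M^c(U))=0$, which means that $U$ is $1$–null.

*Conclusion of the proof for $p\ge2$.* We show by induction on the well-ordered set of types that $h_*(X^\theta_{\mathcal S})=0$ for every $\mathcal M_\theta$–stack $\mathcal S$.

By Lemma 5.4 we may assume that $\mathcal S$ is elementary. Then $h_*(W)=0$ by Proposition 6.1. In Lemma 5.5, the piece $W^0$ is $(p-1)$–null by Theorem 4.2 for $p-1$ and by (H4). The intermediate pieces are $(p-1)$–null by the induction on types. Hence so is $X^\theta_{\mathcal S}$.

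Taking $\mathcal S=\mathcal M_\theta$, we find that every graded piece of $Z_1(U)$ is $(p-1)$–null. So $\Omega M^c(U)=M(Z_1(U))$ is $(p-1)$–null. The variety $U$ is also $1$–null, by the case $p=1$. By (H2) it is $p$–null. This proves Theorem 4.2, and with it Theorems 2.1–2.3. ∎

## 7 Examples and applications

**Example 7.1** (Smooth complete intersections). Let $Y$ be a smooth complex complete intersection of dimension $n\geq 2p$ that satisfies (1.1). Let $b$ be the rank of its primitive middle homology. Then
$$\mathcal Z_p(Y)\simeq K(\mathbb Z^b,n-2p)\times\prod_{i=0}^{n-p}K(\mathbb Z,2i).$$
This applies, for instance, to $2$–cycles on every smooth cubic in $\mathbb P^9$ and on every smooth quartic in $\mathbb P^{16}$.

In particular, algebraic and homological equivalence agree for integral $p$–cycles on $Y$. Moreover, every class in $H_n(Y;\mathbb Z)$ is swept out by a family of algebraic $p$–cycles parametrized by a sphere.

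The next result removes the rational coefficients from the theorem of [ELV], in the range (1.1).

**Corollary 7.2.** *Let $Y$ be as in Theorem 2.1, with all $d_i\ge2$. Then the degree map $CH_l(Y)\to\mathbb Z$ is an isomorphism for $0\le l<p$.*

*Proof.* By Proposition 4.3, $H_k(Y)\cong H_k(\mathbb P^N)$ for $k<N-r$. A single quadric is cellular, and the assertion for it follows at once. In all other cases (1.1) gives $N-r\ge2p$. So $H_{2l}(Y)\cong\mathbb Z$ by the degree, and $H_{2l+1}(Y)=0$.

By [SV], the group $CH_l(Y,1;\mathbb Z/a)$ is isomorphic to $\pi_1(\mathcal Z_l(Y);\mathbb Z/a)$. The latter is zero by Theorem 2.1, or by the Dold–Thom theorem if $l=0$. The former surjects onto the $a$–torsion of $CH_l(Y)$. Hence $CH_l(Y)$ is torsion-free, and by the same theorems it maps onto $H_{2l}(Y)$.

By [ELV, Theorem 4.6], $CH_l(Y)$ has rank one for $l<p$ provided that $\sum\binom{d_i+p-1}{p}\le N$ and, when all $d_i=2$, that $p(r+1)\le N$. Both inequalities follow from (1.1). ∎

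For a complex variety $X$, let $\mathrm{Griff}_l(X)$ and $\mathrm{Cok}_l(X)$ be the kernel and cokernel of $\pi_0\mathcal Z_l(X)\to H_{2l}(X;\mathbb Z)$.

**Corollary 7.3.** *Let $Y\to B$ be a complex family as in Theorem 2.3. Then*
$$\mathrm{Cok}_p(Y)\cong\bigoplus_{l=1}^p\mathrm{Cok}_l(B).$$
*If $2p<N-r$, then also $\mathrm{Griff}_p(Y)\cong\bigoplus_{l=1}^p\mathrm{Griff}_l(B)$.*

*Proof.* For any $X$ we have
$$\mathrm{Cok}_p(X)=\pi_0C_p(X),\qquad\mathrm{Griff}_p(X)=\operatorname{coker}\big(H_{2p+1}(X)\to\pi_1C_p(X)\big).$$
By Theorem 2.3, $C_p(Y)\simeq C_p(\mathbb P(V))$. If $2p<N-r$, then $H_{2p+1}(Y)\to H_{2p+1}(\mathbb P(V))$ is onto, by Proposition 4.3. Now apply the projective bundle formula. ∎

**Example 7.4** (Sharpness). Let $d$ be a prime with $d^p>p+1$. Over the complex torus $B=\mathbb G_m^p$, consider the form
$$F=\sum_{\alpha\in\{0,\dots,d-1\}^p}t^\alpha x_\alpha^d.$$
Here $N=d^p-1$, so (1.1) fails by exactly one.

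The complement $U$ is smooth and affine, of dimension $N+p>2p$. Hence $H_{2p}(U)=0$.

On the other hand, take an extension of $\mathbb C((t_1))\cdots((t_p))$ of degree prime to $d$. In it, the nonzero terms of $F$ have distinct valuations, so $F$ has no nontrivial zero. Thus every $p$–cycle on $Y$ has degree divisible by $d$ over $B$. It follows that $\pi_0\mathcal Z_p(U)$ surjects onto $\mathbb Z/d$, and the conclusion of Theorem 2.3 fails.

**Note 7.5.** The hypothesis $B(\mathbb R)=\emptyset$ is also needed. If $U$ is the complement of the conic without real points in $\mathbb P^2_{\mathbb R}$, then the fixed points of $\mathcal Z_0(U)$ have $\pi_0=\mathbb Z/2$. This is impossible if $\Phi_1$ is an equivalence.

For a single variety, we do not claim that (1.1) is optimal. Hodge theory suggests that Theorem 2.1 holds with rational coefficients as soon as $\sum d_i+(p-1)\max d_i\le N$. Our method does not reach that range, and Example 7.4 shows that no argument which works integrally in families can do so.
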